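\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{introA}{Theorem 1}
\newtheorem*{introB}{Theorem 2}
\newtheorem*{introC}{Theorem 3}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{\sc Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Nv}{\mathcal{N}}
\newcommand{\Sp}{\mathsf{Spc}}
\newcommand{\DR}{\mathsf{D}(R)}
\newcommand{\Cat}{\mathsf{Cat}^{\mathrm{f}}}
\newcommand{\Enr}{\mathsf{Enr}}
\newcommand{\Alg}{\mathsf{Alg}}
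\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\CK}{\mathrm{CKhR}}
\newcommand{\Sk}{\mathcal{S}_\infty}
\newcommand{\id}{\mathrm{id}}

\title{From link homology to homotopy lasagna algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Khovanov--Rozansky $\mathfrak{gl}_N$ complexes of links in the $3$-sphere form an algebra over the $\infty$-operad of lasagna diagrams, whose operations are spaces of surfaces in punctured $4$-balls. This lifts the lasagna algebra of Morrison--Walker--Wedrich from homology to chain complexes. It yields a chain level invariant of smooth oriented $4$-manifolds, as anticipated by Manolescu--Walker--Wedrich, together with a spectral sequence which relates it to the skein lasagna module. The proof uses nerves of linear structures to turn higher coherences into lifting problems governed by homology. Its main geometric step identifies lasagna algebras with enrichments of the $(\infty,2)$-category of tangles.
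\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Khovanov and Rozansky \cite{KR} attach a chain complex $\CK(L)$ to every oriented link $L$ and every integer $N\geq 2$; the case $N=2$ is Khovanov homology. By a theorem of Ehrig, Tubbenhauer and Wedrich \cite{ETW}, a cobordism between links induces a chain map, well defined up to homotopy. This is enough to obtain maps in homology. It is not enough to glue complexes together, because a diagram which commutes only up to unspecified homotopies has no homotopy colimit.

The gluing that one would like to perform is described by a colored operad. A \emph{lasagna diagram} is a surface in a $4$-ball from which some smaller balls have been removed. Its inputs are the links on the inner spheres and its output is the link on the outer sphere. Morrison, Walker and Wedrich \cite{MWW} proved that isotopy classes of lasagna diagrams act on Khovanov--Rozansky homology. They deduced an invariant of smooth $4$-manifolds, the \emph{skein lasagna module}, which detects some exotic smooth structures by work of Ren and Willis \cite{RenWillis}.

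Does this structure exist before taking homology? Manolescu, Walker and Wedrich \cite{ManWW} describe the chain complex valued invariant of $4$-manifolds that one would derive from conjectural ``fully coherent'' complexes; see also the survey \cite{Wedrich}. The closest earlier work is that of Liu, Mazel-Gee, Reutter, Stroppel and Wedrich \cite{LMGRSW}, who construct a coherent braiding on complexes of Soergel bimodules. An analogue for foams is put forward as an expectation in \cite{GMW}. Four-manifolds require more than a braiding, and more than a coherent functor on link cobordisms. Several input balls must be allowed to travel around each other and around the surface. They must also be allowed to rotate, since an oriented manifold has no preferred frames.

We answer the question positively. Let $\LL$ be the $\infty$-operad whose operations are the full spaces of lasagna diagrams, rotations included. Let $\DR$ be the derived $\infty$-category of the ground ring $R=\ZZ[\alpha_1,\ldots,\alpha_N]$ of the equivariant theory.

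\begin{introB}
The complexes $\CK(L)$ form an $\LL$-algebra in $\DR$, whose operations induce the usual cobordism maps up to homotopy.
\end{introB}

Setting $\alpha_i=0$ gives the same statement for the ordinary theory over any commutative ring. We can then form the homotopy colimit over all lasagna diagrams in a given manifold.

\begin{introC}
Every compact oriented smooth $4$-manifold $W$ with a link $L\subset\partial W$ has a skein complex $\Sk(W;L)$, on which diffeomorphisms act coherently, and $\Sk(D^4;L)\simeq\CK(L)$. Over a field, there is a spectral sequence converging to its homology whose column $E^2_{0,*}$ is the skein lasagna module.
\end{introC}

One step of our proof shares an ingredient with the comparison between homotopy operads and $\infty$-operads made by Le Grignou \cite{LG}, which builds on the nerves of Faonte \cite{Faonte} and Lurie \cite{HA}. There, a linear structure is replaced by its nerve, the homotopy groups of the spaces of operations are the homology groups of the complexes of operations, and lifting problems are solved one cell at a time. We use this description of homotopy groups to solve a lifting problem for complexes of foams. This succeeds because a sufficiently fine grid cuts a surface into pieces bounded by unlinks, and the homology of an unlink lies in degree zero.

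This produces a coherent invariant of tangles. The passage to lasagna diagrams rests on the following result, which does not involve link homology. Let $\LL^0\subset\LL$ be the suboperad in which balls are not rotated.

\begin{introA}
For any symmetric monoidal $\infty$-category $\VV$, the $\LL^0$-algebras in $\VV$ are equivalent to the $\EE_2$-monoidal enrichments in $\VV$ of the $(\infty,2)$-category of tangles.
\end{introA}

This is a version with surfaces of Dunn's additivity theorem \cite{Dunn}. We use it in both directions: first to construct an $\LL^0$-algebra, then to prove that its space of automorphisms is homotopy discrete. The second fact reduces the coherent action of $SO(4)$ to a check on the unknot.

Several other ideas are borrowed. The rigidity of simple tangles is due to Bar-Natan \cite{BN}. Checking identities in a semisimple deformation is the strategy of Blanchet \cite{Blanchet} and of \cite{ETW}. That a coherent braiding on complexes can be controlled by discrete data on additive generators is the principle of \cite{LMGRSW}. The skein complex is modeled on the blob complex of Morrison and Walker \cite{Blob}.

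\subsection*{Layout}
Section 1 collects what we need about nerves and link homology. Section 2 introduces the lasagna operad and proves Theorem 1. Section 3 prepares the enrichment to which this theorem is applied. Section 4 proves Theorems 2 and 3. The appendix contains a general position lemma.

\subsection*{Conventions}
\begin{itemize}
\item[$\triangleright$] We embed $R$ in $\CC$ by sending the $\alpha_i$ to algebraically independent numbers. Complexes are graded homologically. We do not keep track of the quantum grading.
\item[$\triangleright$] Links, tangles and surfaces are smooth, oriented and unframed. The coordinates of $\RR^4$ are $(x,t,y,z)$. We write $q=(x,t)$ for the projection of a surface to $\RR^2$.
\item[$\triangleright$] A space of geometric objects is the simplicial set of their smooth families, as in \cite[Section 2.4]{MW}.
\item[$\triangleright$] We denote by $\Sp$ the $\infty$-category of spaces. Limits, colimits and fibers are homotopical. Simplicial operads are viewed as $\infty$-operads through their nerves.
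\end{itemize}

\section{Recollections on nerves and link homology}

This section fixes our language for linear higher categories and lists the known properties of the Khovanov--Rozansky complexes on which the paper relies.

\subsection{Nerves of linear 2-categories}

For a symmetric monoidal $\infty$-category $\VV$, let $\Cat(\VV)$ be the $\infty$-category of categorical algebras of \cite{GH}. These are $\VV$-enriched $\infty$-categories with a space of objects and no completeness condition. It is again symmetric monoidal, and it is functorial for lax symmetric monoidal functors. We set $\Cat_2(\VV):=\Cat(\Cat(\VV))$. The objects of $\Cat_2(\Sp)$ are the $2$-fold Segal spaces \cite[Section 7]{Haugseng}.

The functor $\Map(\mathbf{1},-)$ induces the \emph{nerve} $\Nv:\Cat_2(\VV)\to\Cat_2(\Sp)$. For $\VV=\DR$, it replaces a complex of $2$-morphisms by its Dold--Kan space. So, as for the nerves of \cite[Section 1.3.1]{HA} and \cite[Section 3.6]{LG}, we have
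\begin{equation}\label{eq:DK}
\pi_i\,\Map(f,g)\cong H_i\,\Hom(f,g)\qquad(i\geq0)
\end{equation}
for parallel $1$-morphisms $f,g$ and any base point.

\begin{defin}[Linear 2-category]
A \emph{linear $2$-category} is a complete $\infty$-category enriched in small, idempotent complete, stable $R$-linear $\infty$-categories. We denote its homotopy bicategory by $h\mathcal{E}$.
\end{defin}

Linear $2$-categories form a symmetric monoidal localization of $\Cat_2(\DR)$. The localization functor $\lambda$ replaces each category of morphisms by its perfect modules and then completes. It does not change the complexes of $2$-morphisms between the original $1$-morphisms. We omit $\Nv$ when a linear $2$-category is the target of a map of $2$-fold Segal spaces.

\begin{lemma}\label{lem:trunc}
Let $\mathcal{A}$ be an $R$-linear bicategory, let $\mathcal{E}$ be a linear $2$-category and let $\Phi:\mathcal{A}\to h\mathcal{E}$ be a linear pseudofunctor. Suppose that $\Hom(\Phi f,\Phi g)$ has no homology in positive degrees, for all parallel $f,g$. Then the space of linear lifts $\mathcal{A}\to\mathcal{E}$ of $\Phi$ is contractible.
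\end{lemma}

\begin{proof}
As $\mathcal{A}$ is connective, we may replace the complexes of $\mathcal{E}$ by their connective covers. The lifts are then the sections of $\mathcal{A}\times_{h\mathcal{E}}\mathcal{E}\to\mathcal{A}$, where $\mathcal{A}$ has been completed. This functor is essentially surjective on objects and on $1$-morphisms. By hypothesis, it is a quasi-isomorphism on $2$-morphisms. So it is an equivalence.
\end{proof}

\subsection{The Khovanov--Rozansky complexes}

Let $\WW$ be the following linear bicategory. Its objects are finite sequences of signs. Its $1$-morphisms are the \emph{webs} obtained by composing cups, caps and thick edges $E:(+,+)\to(+,+)$, with identity strands on both sides. Its $2$-morphisms are the equivariant $\mathfrak{gl}_N$ foams of Robert and Wagner \cite{RW}. We set $\BB:=\lambda\WW$. Thus $\BB(P,Q)$ is the idempotent completion of the dg nerve of bounded complexes of sums of webs.

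We use the following facts, for which we refer to \cite{RW,ETW} and, for the last one, also to \cite{Gornik,RoseW}. The oriented resolution of a crossing is placed in degree zero.

\begin{itemize}
\item[(H1)] The modules of $2$-morphisms of $\WW$ are free. Juxtaposition gives linear pseudofunctors $\WW^{\otimes k}\to\WW$, and hence linear functors $\Phi_k:\BB^{\otimes k}\to\BB$. Each point $p$ of an object $P$ gives an endomorphism $\xi_p$ of $\id_P$, called a \emph{dot}. The ring $\mathrm{End}(\id_P)$ is the quotient of $R[\xi_p: p\in P]$ by the relations $\prod_i(\xi_p-\alpha_i)=0$.

\item[(H2)] The Khovanov--Rozansky complex is a pseudofunctor $F_0$ from the bicategory of tangles and isotopy classes of cobordisms to $h\BB$. It commutes with juxtaposition, and dots slide along the strands of a tangle. For parallel tangles $T,T'$, we have $\Hom(F_0T,F_0T')\simeq\CK(\overline{T}\cup T')$. The homology of an unlink is free and lies in degree zero.

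\item[(H3)] Let $\sigma^{\pm1}$ be the two crossings of $(+,+)$, suitably named. Omitting $F_0$, there are exact triangles
\[
\sigma\xrightarrow{\ s\ }\id\xrightarrow{\ \zeta\ }E\xrightarrow{\ w\ }\sigma[1],
\qquad
E\xrightarrow{\ u\ }\id\xrightarrow{\ s'\ }\sigma^{-1}\xrightarrow{\ w'\ }E[1].
\]

\item[(H4)] Over $\CC$, the eigenspaces of the dots split a tangle into \emph{colored tangles}, one for each coloring of its components by the $\alpha_i$. The total homology of the complex of morphisms between two colored tangles has dimension one if the colors agree on the boundary, and vanishes otherwise. A saddle or a disc involving a single color induces an isomorphism. The summands of $E$ in which the two incoming points have the same color vanish.
\end{itemize}

\section{Lasagna algebras and enrichments of tangles}

In this section, we define the lasagna operad and the $2$-category of surfaces with cone points. We show that cone points are free generators, and we deduce Theorem 1.

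\subsection{The lasagna operad}

For a link $L\subset S^3$, let $C(L)\subset\RR^4$ be the union of the origin, called the \emph{apex}, and of the rays through $L$.

\begin{defin}[The operads $\LL$ and $\LL^0$]
The colors of $\LL$ are the links in $S^3$. The space $\LL(L_1,\ldots,L_r;L)$ consists of the tuples $(e_1,\ldots,e_r,S)$ where
\begin{itemize}
\item[$\triangleright$] the $e_i$ are orientation preserving similarities which send the unit ball $D^4$ to balls in $D^4$ with disjoint interiors,
\item[$\triangleright$] $S\subset\RR^4$ is a closed subset which is a surface away from the centers of these balls, and which agrees with $e_iC(L_i)$ in $e_iD^4$ and with $C(L)$ outside $D^4$.
\end{itemize}
Composition is given by substitution into the balls. The suboperad $\LL^0$ consists of the operations in which the $e_i$ are composites of translations and dilations.
\end{defin}

By shrinking, we may always deform to the subspace where the balls are disjoint and interior. There the isotopy extension theorem applies. It shows that $\LL^0(L_1,\ldots,L_r;L)$ is the homotopy fiber of the map
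\begin{equation}\label{eq:rot}
\LL(L_1,\ldots,L_r;L)\longrightarrow SO(4)^r
\end{equation}
which records the rotations. Isotopic links are equivalent colors in both operads.

\begin{defin}[Upright link]
A link $L$ is \emph{upright} if, on $C(L)\setminus\{0\}$, we have $|y|,|z|<\max(|x|,|t|)$, the map $q$ is a local diffeomorphism where $|t|\leq|x|$, and $x$ is a Morse function on the slices $t=\pm1$.
\end{defin}

The cone on an upright link meets the boundary of the cube $[-2,2]^4$ in two tangles, on the faces $t=\pm2$, joined by braids on the faces $x=\pm2$. Up to isotopy, every pair of parallel tangles arises in this way, and so does every link. In the rest of this section we restrict $\LL^0$ to the upright colors, which does not change its algebras.

\subsection{Grids}

A \emph{grid} of size $(m,n,k,l)$ consists of \emph{cuts} $x_0\leq\cdots\leq x_m$, $t_0\leq\cdots\leq t_n$, $y_0\leq\cdots\leq y_k$ and $z_0\leq\cdots\leq z_l$. Its \emph{box} is the product of the four intervals that they span. Each cut determines a hyperplane, whose intersection with the box is called a \emph{wall}. The walls divide the box into \emph{cells}. A wall is \emph{admissible} for a surface $S$ with cone points if it contains no apex and
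\begin{itemize}
\item[$\triangleright$] for a $y$-wall or a $z$-wall, it does not meet $S$;
\item[$\triangleright$] for an $x$-wall, $q$ is a local diffeomorphism at each point of $S$ on it;
\item[$\triangleright$] for a $t$-wall, $t$ is a submersion at each point of $S$ on it.
\end{itemize}
A grid is admissible if all its walls are. These conditions are open, and they pass to smaller walls.

\begin{defin}[Surfaces with cone points]
Let $A=(A_L)$ be a family of spaces indexed by the upright links. A point of $\TT[A]_{m,n,k,l}$ consists of
\begin{itemize}
\item[$\triangleright$] a grid, and finitely many round balls with disjoint interiors in its open cells, each labeled by a point of some $A_L$;
\item[$\triangleright$] the germ near the box of a surface for which the grid is admissible, and which is the translate of $C(L)$ in each ball labeled by $A_L$.
\end{itemize}
Forgetting and repeating cuts makes $\TT[A]$ a $4$-fold simplicial space. We set $\TT:=\TT[\emptyset]$.
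\end{defin}

For fixed size, one may assume that the cuts are distinct, and then move them to standard positions, after shrinking the balls. Germs can be glued, and restriction to a union of walls is a fibration by isotopy extension. So $\TT[A]$ satisfies the Segal condition in each direction, as for the usual bordism categories \cite{CS}. It is contractible if $k=0$ or $l=0$, and it does not depend on $n$ if $m=0$. By additivity \cite[Theorem 5.1.2.2]{HA}, it is therefore an $\EE_2$-algebra in $2$-fold Segal spaces.

The underlying $2$-fold Segal space of $\TT$ presents the $(\infty,2)$-category of tangles. Its objects are signed configurations in the $(y,z)$-plane, its $1$-morphisms are tangles, and its $2$-morphisms form the spaces of embedded cobordisms. The map $\TT\to\TT[A]$ is an equivalence on objects and on $1$-morphisms.

\begin{defin}[Enrichment]
An \emph{enrichment} of $\TT$ in $\VV$ is an $\EE_2$-algebra $\XX$ in $\Cat_2(\VV)$, with a map of $\EE_2$-algebras $\TT\to\Nv\XX$ which is an equivalence on the spaces of objects and of $1$-morphisms. Enrichments form an $\infty$-category $\Enr(\VV)$. For an upright link $L$, we let $\XX(L)\in\VV$ be the object of $2$-morphisms between the two tangles defined by $L$.
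\end{defin}

Let $\LL^0(A)$ be the free $\LL^0$-algebra on $A$. The space $\TT[A](L)$ consists of the surfaces with labeled balls in $[-2,2]^4$ which agree with $C(L)$ near the boundary. Dilating towards the origin shows that the inclusion
\begin{equation}\label{eq:free}
\LL^0(A)(L)\longrightarrow\TT[A](L)
\end{equation}
is an equivalence.

\begin{defin}[Tame surface]
Near a point of a surface, choose coordinates $(v_1,v_2)$, translate $x$ and $t$ so that they vanish at the point, and let $J$ be the Jacobian of $q$. The surface is \emph{tame} if, at every point other than an apex, the three ideals
\[
(x,t),\qquad(\partial_1t,\partial_2t),\qquad(t,J)
\]
have finite codimension in the ring of germs.
\end{defin}

On a tame surface, the fibers of $q$ are discrete, the critical points of $t$ are isolated, and the critical points of $q$ are isolated within each level of $t$. The cone on an upright link is tame, and these three properties also hold near its apex. By Lemma \ref{lem:tame} of the appendix, restricting to tame surfaces does not change our spaces up to equivalence.

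\subsection{A local-to-global principle}

Let $G$ be the $d$-fold simplicial space of grids in $\RR^d$ and let $M$ be a space of geometric objects. Let $Y\subset X\subset M\times G$ be multisimplicial subspaces defined by conditions which are open in each smooth family. For a point $\mu$ of $M$, we view the fibers $Y_\mu\subset X_\mu$ as discrete multisimplicial sets.

A \emph{finite pair} at $\mu$ is an inclusion $K'\subset K$ of finite multisimplicial subsets of $Y_\mu$ and $X_\mu$. It lies in an external product $\Delta^{n_1}\boxtimes\cdots\boxtimes\Delta^{n_d}$. An \emph{inflation} of the pair is its preimage under a product of surjections $\Delta^{n_i'}\to\Delta^{n_i}$. Inflations map to the arrow $Y\to X$ through $K'\to K$.

\begin{lemma}\label{lem:local}
Let $\mathcal{C}$ be a class of arrows over $Y\to X$ which is closed under colimits. Call a finite pair a \emph{model} if all its inflations belong to $\mathcal{C}$. If every finite pair at every point is contained in a model, then $Y\to X$ belongs to $\mathcal{C}$.
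\end{lemma}

\begin{proof}
The space $M$ is the colimit of its families over Euclidean spaces, and $Y\to X$ is the colimit of the corresponding pullbacks. So we may assume that $M$ is a Euclidean space, and work with topological spaces.

A \emph{chart} consists of an open set $V\subset M$, finite unions of open intervals $O_1,\ldots,O_d$, and multisimplicial sets $K'\subset K\subset\boxtimes_i\Delta^{\pi_0O_i}$. It defines open subspaces $\chi'\subset\chi$ of $M\times G$: we take the product of $V$ with the grids whose cuts lie in the $O_i$ and whose sequence of components lies in $K'$, respectively $K$. We require that $\chi'\subset Y$, that $\chi\subset X$, and that all inflations of $K'\subset K$ belong to $\mathcal{C}$ at every point of $V$. The arrow $\chi'\to\chi$ is equivalent to $V\times K'\to V\times K$, so it belongs to $\mathcal{C}$. We order the charts by inclusion of $\chi'$ and $\chi$.

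By \cite[Theorem A.3.1]{HA}, a space is the colimit of a diagram of open subsets as soon as, for each point, the indices of the subsets containing it form a weakly contractible category. So fix a point $(\mu,g)$ of $X$ or of $Y$, and finitely many charts $c_j$ containing it. In each direction, choose a finite set which contains the cuts of $g$ and meets all the intervals of all the $c_j$. Let $D_j$ be the finite pair formed by the grids of $c_j$ with cuts in these sets. It is an inflation of the pair of $c_j$, and it depends monotonically on $c_j$. Choose a model $D$ containing $g$ and all the $D_j$. Thickening the cuts by a small $\varepsilon$, and $\mu$ to a small ball, gives charts
\[
c_j\ \geq\ D_j^\varepsilon\ \leq\ D^\varepsilon
\]
which contain $(\mu,g)$. So the ordered set of charts containing $(\mu,g)$ is nonempty, and each finite part of it contracts in it. Hence $Y\to X$ is the colimit of the arrows $\chi'\to\chi$.
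\end{proof}

A map of multisimplicial spaces is a \emph{Segal equivalence} if it induces an equivalence on maps into every object which is Segal in each direction. This holds as soon as it holds in one direction, for each fixed degree in the others. We will use one example: the inclusion into $\Delta^n$ of a union of faces $\Delta^{\{i,i+1,\ldots,j\}}$ which contains the spine. Indeed, the spine includes into both by a Segal equivalence, as one sees by attaching these faces from left to right.

\subsection{Cone points are free generators}

\begin{prop}\label{prop:free}
The functor $A\mapsto\TT[A]$ is left adjoint to the evaluation functor $\mathrm{ev}:\XX\mapsto(\XX(L))_L$ on $\Enr(\Sp)$.
\end{prop}

\begin{proof}
The unit sends a point of $A_L$ to the cone $C(L)$ in the cube $[-2,2]^4$. Sifted colimits in $\Enr(\Sp)$ are computed levelwise, and $\TT[-]$ preserves them. So we may assume that $A$ is a finite set.

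We first change the model. Let $M$ be the space of tame surfaces in an open box $\Omega\subset\RR^4$, with apexes labeled by $A$. Each apex is the center of a given ball, in which the surface is the prescribed cone and has no other apex. Let $X$ be the space of such surfaces with an admissible grid in $\Omega$; the walls may now cross the balls. Both $X$ and $\TT[A]$ map to the space of grids with a germ of surface with labeled apexes. Both maps are equivalences, by Lemma \ref{lem:tame} and because $\Omega$ and the balls can be shrunk.

Let $X_0\subset X$ consist of the grids whose box contains no apex or lies in the interior of one ball. For $j=1,2,3,4$, let $X_j$ consist of the grids whose box can be cut into boxes of $X_{j-1}$ by admissible walls in the direction $z$, $y$, $x$, $t$ respectively. These conditions are open and pass to smaller admissible boxes.

\emph{We have $X_4=X$.} Consider an admissible box $B\times D$, where $B$ lies in the $(x,t)$-plane, and fix a level $\tau$. Above a point of $B$ at this level, the surface has finitely many points, all interior to $D$. Cut $D$ in the directions $y$ and $z$, away from these points, so finely that each apex among them lies in a rectangle interior to its ball. The same cuts work above a neighborhood of the point. So $B'\times D$ belongs to $X_2$ whenever $B'$ is admissible and lies in this neighborhood. At the level $\tau$, only finitely many points are critical values of $q$ or images of apexes. By compactness, we can therefore cut this level, away from them, into segments contained in such neighborhoods. These $x$-cuts remain admissible near $\tau$. So every thin admissible slab near $\tau$ belongs to $X_3$. Finally, all but finitely many $t$-walls are admissible, and we conclude by compactness again.

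\emph{Each inclusion $X_{j-1}\subset X_j$ is a Segal equivalence.} Regard the cuts in the three other directions as part of $M$, and apply Lemma \ref{lem:local} with $d=1$. A fiber of $X_j$ is the nerve of a disjoint union of linear orders, and its vertices lie in $X_0$. Every edge can be subdivided into edges of $X_{j-1}$. So every finite pair is contained in a pair $K\cap X_{j-1}\subset K$, where $K$ is a disjoint union of simplices whose spines lie in $X_{j-1}$. This pair and its inflations are instances of the example above.

\emph{The structure of $X_0$.} The grids without apex form a union of components $X_\emptyset\simeq\TT$. We claim that the grids of a given size, with an apex of given label in a given cell, form a contractible space. After shrinking $\Omega$ and translating, the surface is $C(L)$, and the sign of every cut is prescribed. All nonzero $t$-cuts are admissible. The critical values of $q$ form rays in the region $|t|>|x|$. So the admissibility of the $x$-walls is a system of linear inequalities in the $x_i$, $t_0$ and $t_n$, which has solutions. Since the cone is a union of rays, the remaining walls are admissible if and only if its part above $[x_0,x_m]\times[t_0,t_n]$ projects into the open $(y,z)$-cell containing the origin. This is a nonempty convex open condition on the remaining cuts. The claim follows.

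Let $\square=(\Delta^1)^{\boxtimes4}$. Its multisimplices of size $(m,n,k,l)$ which are not in $\partial\square$ correspond to the cells of a grid of this size. By the claim, $X_0$ is levelwise the pushout of $A\times\partial\square\to A\times\square$ along $A\times\partial\square\to X_\emptyset$. Hence a map $\TT[A]\to\XX$ under $\TT$ amounts to a point of $\XX(L)$ for each element of each $A_L$.
\end{proof}

\subsection{Lasagna algebras are enrichments}

\begin{thm}\label{thm:add}
For any symmetric monoidal $\infty$-category $\VV$, there is an equivalence
\[
\Enr(\VV)\simeq\Alg_{\LL^0}(\VV)
\]
which commutes with evaluation at upright links.
\end{thm}

\begin{proof}
\emph{The case of spaces.} The functor $\mathrm{ev}$ preserves sifted colimits. It is conservative, since every pair of parallel tangles comes from an upright link. So it is monadic \cite[Theorem 4.7.3.5]{HA}. Substitution into the balls gives maps $\TT[\LL^0(A)]\to\TT[A]$, which make $\TT[-]$ a strict right module over the monad $\LL^0(-)$. Both functors preserve weak equivalences, because the symmetric groups permute the balls freely. By Proposition \ref{prop:free}, this module structure amounts to a map of monads $\LL^0(-)\to\mathrm{ev}\,\TT[-]$. Its underlying transformation is \eqref{eq:free}, so it is an equivalence.

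\emph{Commutative monoids.} A commutative monoid $H$ in spaces gives an enrichment $H_\TT$, all of whose spaces of $2$-morphisms are $H$, and in which every surface is sent to the unit. We claim that the corresponding $\LL^0$-algebra is pulled back from the commutative operad, naturally in $H$. The construction $H\mapsto H_\TT$ makes the forgetful functor $\iota$ from commutative monoids to spaces into an $\LL^0$-algebra. The space $\Map(\iota^r,\iota)$ is the free commutative monoid on $r$ generators, in which the component of the product of all the generators is contractible. These components form the commutative operad. Counting the apexes of each label is a map of enrichments $\TT[A]\to(\mathbb{N}^A)_\TT$ for finite $A$. So every operation of $\LL^0$ lands in these components, which proves the claim.

\emph{The general case.} With a fixed space of objects, enriched categories are algebras over an operad \cite{GH}. So, like algebras, they are compatible with diagram categories, with slices over a commutative algebra, and with full suboperads. Applying this at both levels of enrichment, we get
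\[
\Enr\big(\mathrm{Fun}(\Delta^{op},\Sp)_{/H}\big)\simeq\mathrm{Fun}\big(\Delta^{op},\Enr(\Sp)\big)_{/H_\TT}
\]
for any simplicial commutative monoid $H$. The same formula holds for $\LL^0$-algebras. So the first two steps prove the theorem for $\mathrm{Fun}(\Delta^{op},\Sp)_{/H}$.

Enlarging the universe, we may assume that $\VV$ is small. Take for $H$ the complete Segal space of $\VV$. The lax symmetric monoidal functor $v\mapsto(\VV_{/v}\to\VV)$ embeds $\VV$ as a full suboperad of this slice, because the Yoneda lemma gives
\[
\Map_{/\VV}(\VV_{/v_1}\times\cdots\times\VV_{/v_r},\VV_{/v})\simeq\Map(v_1\otimes\cdots\otimes v_r,v)\qquad(r\geq0).
\]
It remains to restrict the equivalence to the objects whose values lie in $\VV$.
\end{proof}

\section{The enrichment by foams}

Here we construct an enrichment of $\TT$ in $\DR$ and we determine enough of its automorphisms. We first lift $F_0$ to the nerve of $\BB$, and then transport the $\EE_2$-structure of $\TT$ to $\BB$.

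\subsection{Small rectangles are bounded by unlinks}

Let $U\subset\RR^2$ be a bounded open set, and let $S\subset\RR^2\times U$ be a tame surface without apex which is closed in $\RR^4$. Then $q$ is proper, and we only need grids in the $(x,t)$-plane. The \emph{link} of an admissible rectangle $B$ is $q^{-1}(\partial B)$, viewed in the $3$-sphere $\partial(B\times D)$ for a large disc $D$. It is the link $\overline{T}\cup T'$, where $T$ and $T'$ are the source and the target of the cobordism above $B$. Its isotopy class is constant in families of admissible rectangles. This also defines it for degenerate rectangles.

\begin{lemma}\label{lem:unlink}
Suppose that $(a,\tau)$ and $(b,\tau)$ are regular values of $q$, with at most one critical value on the segment between them. If $c\leq\tau\leq d$ are close enough to $\tau$ and $B=[a,b]\times[c,d]$ is admissible, then the link of $B$ is an unlink.
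\end{lemma}

\begin{proof}
We may assume that $c<\tau<d$. Let $o$ be the critical value, or any interior point of the segment if there is none. For $c$ and $d$ close to $\tau$, we can shrink $[a,b]$ around $o$ through admissible rectangles. So we may assume that $B$ lies in a prescribed neighborhood of $o$. Let $p_1,\ldots,p_r$ be the points above $o$. Then $q^{-1}(B)$ is a disjoint union of compact surfaces $S_i\subset B\times D_i$, where $S_i$ is close to $p_i$ and the $D_i$ are disjoint discs. The $\partial S_i$ lie in disjoint balls of the $3$-sphere, so it is enough to show that each of them is an unknot.

Above the complement of $o$, the level $\tau$ of $S_i$ is a finite covering, whose sheets converge to $p_i$. So this level is a finite star. We may assume that $t$ has no critical point on $S_i$ at any other level. By Ehresmann's theorem, shrinking $[c,d]$ around $\tau$ then induces a homotopy equivalence on $S_i$. By continuity of \v{C}ech cohomology, $S_i$ is acyclic. So it is a disc and $\partial S_i$ is a knot.

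If $dq\neq0$ at $p_i$, there is a linear form $\ell$ in $(y,z)$ such that $(q,\ell)$ is an embedding near $p_i$. Then $\partial S_i$ is isotopic to a simple closed curve on the annulus $\partial B\times I$, for a segment $I\subset D_i$, and is trivial. If $dq=0$ at $p_i$, then $(y,z)$ is an embedding near $p_i$. So $\partial S_i$ is the graph of a map $\gamma\to\partial B$, for a Jordan curve $\gamma\subset D_i$. It is a curve of type $(n,1)$ on the standard torus $\partial B\times\gamma$, and is trivial again.
\end{proof}

\subsection{The tangle invariant lifts to the nerve}

\begin{prop}\label{prop:lift}
Let $G_0:\TT^k\to h\BB$ be a functor. Suppose that $\Hom(G_0T,G_0T')$ has no homology in positive degrees whenever $T$ and $T'$ are parallel $k$-tuples such that all the $\overline{T_i}\cup T'_i$ are unlinks. Then the space of lifts $\TT^k\to\BB$ of $G_0$ is contractible.
\end{prop}

\begin{proof}
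Let $U$ be a union of $k$ disjoint squares, and let $X$ be the bisimplicial space of surfaces as above with an admissible grid. Stretching a neighborhood of the rectangle over the whole plane, and using Lemma \ref{lem:tame}, we get $X\simeq\TT^k$. Call a bisimplicial space over $X$ \emph{rigid} if the space of lifts of $G_0$ over it is contractible. Rigid objects are closed under colimits and invariant under Segal equivalences. We apply Lemma \ref{lem:local} with $Y=\emptyset$.

\emph{Cells.} By \eqref{eq:DK}, the space of $2$-morphisms attached to an unlink is homotopy discrete. This applies to the endomorphisms of an identity $1$-morphism. So the automorphism space of an object is $1$-truncated, and a vertex is rigid. A vertical edge imposes no further data. A horizontal edge with at most one critical value is rigid, since by Lemma \ref{lem:unlink} its image has a homotopy discrete space of automorphisms. Finally, consider a rectangle whose link is an unlink, with a lift on its boundary. The extensions to the rectangle form one component of a homotopy discrete space, so they form a contractible space.

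\emph{Inflations.} The functor $\BB\to h\BB$ reflects the invertibility of $1$-morphisms and $2$-morphisms, and both nerves are complete. So collapsing $\Delta^1$ to $\Delta^0$ in one factor of $\Delta^m\boxtimes\Delta^n$ does not change the space of lifts, for $m,n\leq1$. By the Segal condition, the same holds for all products of surjections. A finite $K$ is the colimit of its nondegenerate faces, and an inflation of $K$ is the colimit of their preimages. So a rigid $K$ is a model.

\emph{Models.} Fix a surface. Consider finite planar graphs $\Gamma$ with horizontal and vertical edges, such that the vertices and the vertical edges consist of regular values of $q$, and $t$ has no critical point above the horizontal edges. Let $K(\Gamma)$ be the bisimplicial set of grids whose lines lie in $\Gamma$ and whose nodes are vertices of $\Gamma$. Any finite set of admissible grids lies in some $K(\Gamma_0)$. It remains to enlarge $\Gamma_0$ to a graph $\Gamma$ such that $K(\Gamma)$ is rigid.

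Let $[a,b]\times[c,d]$ be the smallest rectangle containing $\Gamma_0$. For $\tau\in[c,d]$, choose a finite set $\Xi_\tau\subset[a,b]$ of abscissae of regular values at the level $\tau$. We ask that it contain those of the vertices and vertical edges of $\Gamma_0$ at this level, and that there be at most one critical value between two consecutive elements. Choose an open interval $I_\tau$ centered at $\tau$, so small that
\begin{itemize}
\item[$\triangleright$] $\Xi_\tau\times I_\tau$ consists of regular values,
\item[$\triangleright$] Lemma \ref{lem:unlink} applies within $I_\tau$ to consecutive elements of $\Xi_\tau$,
\item[$\triangleright$] no vertex of $\Gamma_0$ has its level in $I_\tau\setminus\{\tau\}$.
\end{itemize}
Take a minimal subcover of $[c,d]$, with centers $\tau_1<\cdots<\tau_r$. The levels of the vertices of $\Gamma_0$ are among these centers. Choose $s_0<\tau_1<s_1<\cdots<\tau_r<s_r$ such that $[s_{i-1},s_i]\subset I_{\tau_i}$ and $t$ has no critical point above $[a-1,b+1]\times\{s_i\}$. Let $\Gamma$ be the union of $\Gamma_0$, of the segments $\Xi_{\tau_i}\times[s_{i-1},s_i]$, and of a horizontal segment at each level $s_i$ which contains $[a,b]$ and has regular endpoints. Add vertices so that each horizontal edge contains at most one critical value.

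Now cut $\Gamma$ along the levels $s_i$. Then cut each strip along its vertical segments. Then cut each rectangle along the segment of $\Gamma_0$ which crosses it, if there is one. At each stage, the cutting line can be inserted into any grid which straddles it. So the union of the two sides includes into the whole by a Segal equivalence: for fixed cuts in the other direction, it is a disjoint union of inclusions $\Delta^m\vee\Delta^n\subset\Delta^{m+n}$. The two sides meet along a segment.

We are thus reduced to segments, and to rectangles with subdivided sides whose links are unlinks. A segment is Segal equivalent to its spine, so it is rigid. For a rectangle, $K$ is obtained from the union of its four sides by attaching one cell $\Delta^1\boxtimes\Delta^1$, so it is rigid too.
\end{proof}

By (H2), this proposition applies to $F_0$. Let $F:\TT\to\BB$ be its lift. Let $c_k\in\EE_2(k)$ be the operation which places $k$ squares side by side. The proposition also shows that the identification of (H2) lifts to an equivalence $F c_k\simeq\Phi_kF^k$.

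\subsection{Linear functors are determined by tangles and dots}

Let $c\in\EE_2(k)$ and let $\Psi:\BB^{\otimes k}\to\BB$ be a linear functor. The points of a configuration $c(P_1,\ldots,P_k)$ are those of the $P_i$. We say that an equivalence $\theta:Fc\simeq\Psi F^k$ \emph{respects dots} if its components intertwine $\xi_p$ and $\Psi(\xi_p)$ in $h\BB$, for all these points $p$.

\begin{lemma}\label{lem:extend}
The space of pairs $(\Psi,\theta)$, where $\theta:\Phi_kF^k\simeq\Psi F^k$ respects dots, is contractible.
\end{lemma}

\begin{proof}
Write $\Phi=\Phi_k$. Tangles and webs will mean $k$-tuples of them. We must show that restriction identifies the equivalences $\Phi\simeq\Psi$ with the equivalences $\Phi F^k\simeq\Psi F^k$ which respect dots. By Lemma \ref{lem:trunc}, the former are the linear pseudonatural equivalences between the two pseudofunctors $\WW^{\otimes k}\to h\BB$. By Proposition \ref{prop:lift}, the latter can also be computed in $h\BB$. So we are comparing two groupoids.

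By (H3) and (H4), the following holds over $\CC$. When the two incoming colors are equal, $s$ and $s'$ are isomorphisms. When they are distinct and keep their positions, $\zeta$ and $u$ are isomorphisms. When they are distinct and are exchanged, $w$ and $w'$ are isomorphisms. In particular, every web is a sum of shifted colored tangles, and every tangle is a sum of shifted summands of webs.

\emph{Restriction is fully faithful.} A morphism in either groupoid is a family of $2$-isomorphisms indexed by the objects. It must satisfy one equation for each web, respectively each tangle. The equations for webs imply those for all $1$-morphisms of $\BB^{\otimes k}$, by Lemma \ref{lem:trunc}. Conversely, the equations for tangles imply those for webs over $\CC$, by passing to sums, shifts and summands. They then hold over $R$, because they take place in free modules.

\emph{Every $\theta$ which respects dots extends.} After conjugating $\Psi$ by the components of $\theta$, we may view $\theta$ as a family of isomorphisms $\theta_T:\Phi T\to\Psi T$ compatible with composition. Call a morphism $f:T\to T'$, of any degree, \emph{natural} if $\theta_{T'}\Phi(f)=\Psi(f)\theta_T$. Natural morphisms are stable under linear combinations, under both compositions and under inversion. Cobordisms and dots are natural, and so are the projections onto colored summands.

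Consider the triangles of (H3), with any identity strands beside them. By (H4), on each colored summand, $s$ and $s'$ vanish or are multiples of the map induced by a twisted band. So they are natural over $\CC$. The equations take place in the homology of an unlink, so they hold over $R$. As $\Phi$ and $\Psi$ are exact, we can complete $(\theta_\sigma,\theta_\id)$ to an isomorphism of triangles. This defines $\theta_E:\Phi E\to\Psi E$ such that $\zeta$ and $w$ are natural.

On each colored summand, $u$ vanishes or is a multiple of $\zeta^{-1}$. So $u$ is natural, first over $\CC$ and then over $R$. The second triangle now gives an isomorphism $\theta':\Phi\sigma^{-1}\to\Psi\sigma^{-1}$ for which $s'$ and $w'$ are natural. It differs from $\theta_{\sigma^{-1}}$ by a unit of $\mathrm{End}(\Phi\sigma^{-1})\cong\mathrm{End}(\id_P)$. By (H1), this ring is reduced and nonnegatively graded, with $\ZZ$ in degree zero. So the unit is $\pm1$. It is $1$, because $s'$ is natural for both isomorphisms and is nonzero over $\CC$. Hence $w'$ is natural.

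Extend $\theta$ by composition to all formal composites of tangles and thick edges. Over $\CC$, such a composite splits into shifted colored tangles by natural morphisms. Now two colored tangles with the same colored boundary are related by isotopies, crossing changes, and saddles and discs of a single color. Each of these moves gives a natural isomorphism of some degree. For a crossing change, we use $s$ and $s'$ if the colors agree, and $w$ and $w'$ otherwise. By (H4), every morphism between two colored tangles is a multiple of such an isomorphism, or zero. So all morphisms between our composites are natural over $\CC$. Between webs, this holds over $R$ by freeness.

We have obtained a linear pseudonatural equivalence on $\WW^{\otimes k}$, and therefore an equivalence $\Phi\simeq\Psi$. Its value on a tangle agrees with $\theta$ over $\CC$, since tangles are sums of shifted summands of webs. For a cup, a cap or a crossing, the endomorphisms form a free module, so the two agree over $R$. They then agree on all tangles, by composition and isotopy.
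\end{proof}

\begin{prop}\label{prop:braid}
There is an $\EE_2$-algebra structure on the linear $2$-category $\BB$ for which $F$ is a map of $\EE_2$-algebras. Its automorphisms under $\TT$ which fix the dots form a contractible space.
\end{prop}

\begin{proof}
Let $f:R[\TT]\to\BB$ be the linear functor adjoint to $F$. It is an object of the symmetric monoidal $\infty$-category of arrows between linear $2$-categories. Pull back its endomorphism operad along the action of $\EE_2$ on its source. We get an operad with one color $\mathcal{P}\to\EE_2$, whose sections are the desired structures. The fiber over $c\in\EE_2(k)$ is the space of pairs $(\Psi,\theta:Fc\simeq\Psi F^k)$.

Let $\mathcal{P}'\subset\mathcal{P}$ consist of the pairs which respect dots. This condition is stable under composition and permutations. It is invariant under homotopy, since dots slide along the braid traced by a path in $\EE_2(k)$. So $\mathcal{P}'$ is a suboperad made of components. By Lemma \ref{lem:extend}, its fiber over $c_k$ is contractible. Since $\EE_2(k)$ is connected, $\mathcal{P}'\to\EE_2$ is an equivalence. This gives a section, whose component in the space of all sections is contractible.

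Forgetting the $\EE_2$-structure sends the automorphisms of the statement to the fiber of $\mathcal{P}'(1)$, which is contractible. The fiber of this forgetful map is the loop space of the space of sections, which is contractible too.
\end{proof}

\section{The lasagna algebra and the skein complex}

We now combine the two previous sections, add the rotations, and pass to $4$-manifolds.

\subsection{The Khovanov--Rozansky complexes form a lasagna algebra}

Consider a cobordism $\Sigma$ in $\RR^3\times[0,1]$ from a split union $L_1\sqcup\cdots\sqcup L_r$ to $L$. Coning off each $L_i$ downwards turns it into a lasagna diagram. Up to isotopy, every lasagna diagram is of this form, since generic arcs from the inner spheres to the outer one miss the surface. This is how the operations in homology are defined in \cite{MWW}.

\begin{thm}\label{thm:main}
There is an $\LL$-algebra $Z$ in $\DR$ such that $Z(L)\simeq\CK(L)$, and such that the operation attached to a cobordism $\Sigma$ as above is homotopic to
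\[
\CK(L_1)\otimes\cdots\otimes\CK(L_r)\cong\CK(L_1\sqcup\cdots\sqcup L_r)\xrightarrow{\ F_0(\Sigma)\ }\CK(L).
\]
\end{thm}

\begin{proof}
\emph{The algebra without rotations.} Pull back the complexes of $2$-morphisms of $\BB$ to the objects and $1$-morphisms of $\TT$. By Proposition \ref{prop:braid}, this gives an enrichment $\BB_\TT$ in $\DR$. Let $Z^0$ be the $\LL^0$-algebra attached to it by Theorem \ref{thm:add}. By (H2), we have $Z^0(L)\simeq\CK(L)$. Represent links in $\RR^3$ by upright links whose lower tangle is empty. In $\TT[A]$, the diagram of $\Sigma$ is then the juxtaposition of $r$ generators, followed by the $2$-morphism $\Sigma$ of $\TT$. So it acts by the stated formula.

\emph{Its automorphisms.} The pullback $\mathcal{E}\mapsto\mathcal{E}_\TT$, from $\EE_2$-monoidal linear $2$-categories under $\TT$ to enrichments, is right adjoint to $\lambda$. The counit $\lambda\BB_\TT\to\BB$ is an equivalence. Indeed, $F$ is essentially surjective, and by (H3) tangles generate each category $\BB(P,Q)$ under shifts, cones and retracts. So $\Aut(Z^0)$ is the space of automorphisms of the $\EE_2$-algebra $\BB$ under $\TT$. By Proposition \ref{prop:braid}, it is equivalent to a discrete group $\Pi$, and an element of $\Pi$ which fixes the dots is trivial. The dot on a single strand is a class in the homology of an unknot, and the other dots come from it by juxtaposition. Hence an element of $\Pi$ which acts trivially on the homology of the unknot is trivial.

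\emph{Rotations.} Let $G=SO(4)$. The maps \eqref{eq:rot} define a map of $\infty$-operads $\LL\to BG^{\sqcup}$, whose pullback to the commutative operad is $\LL^0$. In this situation $G$ acts on $\LL^0$, and $\LL$-algebras are the homotopy fixed points of $G$ on $\LL^0$-algebras. This is \cite[Theorem 2.3.3.23]{HA}, applied to the pullback of the approximation $BG\times\mathrm{Fin}_*\to BG^{\sqcup}$ of \cite[Section 2.4.3]{HA}. As $G$ is connected, it preserves the component $B\Pi$ of $Z^0$. So we need a section of a fibration
\[
B\Pi\longrightarrow Q\longrightarrow BG.
\]
Let $\rho\in\Pi$ be the image of the generator of $\pi_2BG=\pi_1G=\ZZ/2$. On $Z^0(L)$, it acts through the image of this generator under the connecting map $\pi_1G\to\pi_0\LL^0(L;L)$ of \eqref{eq:rot}. Take for $L$ the unit circle of a plane. The rotations of this plane form a loop which generates $\pi_1G$ and preserves $C(L)$. So this loop lifts to $\LL(L;L)$, and $\rho$ acts trivially on the homology of the unknot. Therefore $\rho=1$.

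It follows that $Q\to BG$ is an isomorphism on $\pi_i$ for all $i\geq2$. Since $BG$ is simply connected, the universal cover of $Q$ maps to $BG$ by an equivalence. This gives the section, and hence an $\LL$-algebra $Z$ which restricts to $Z^0$.
\end{proof}

\subsection{The skein complex of a 4-manifold}

Let $W$ be a compact oriented smooth $4$-manifold and let $L\subset\partial W$ be a link. A \emph{skein} with inputs $L_1,\ldots,L_r$ consists of orientation preserving embeddings $e_i:D^4\to\mathrm{int}\,W$ with disjoint interiors, and of a properly embedded surface with boundary $L$ which is the image of $C(L_i)$ in the $i$-th ball. By substitution, the spaces of skeins form a right $\LL$-module, that is, a presheaf on the symmetric monoidal envelope $\mathrm{Env}(\LL)$. Let $\mathcal{C}(W;L)$ be its $\infty$-category of elements.

\begin{defin}[Skein complex]
The \emph{skein complex} of $(W,L)$ is
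\[
\Sk(W;L):=\mathrm{colim}\Big(\mathcal{C}(W;L)\longrightarrow\mathrm{Env}(\LL)\xrightarrow{\ Z\ }\DR\Big).
\]
\end{defin}

\begin{thm}\label{thm:skein}
The skein complex has the following properties.
\begin{enumerate}
\item It is an invariant of $(W,L)$, and the topological group of orientation preserving diffeomorphisms of this pair acts on it in $\DR$.
\item We have $\Sk(D^4;L)\simeq\CK(L)$, and disjoint unions are sent to tensor products.
\item For any map from $R$ to a field $\Bbbk$, there is a spectral sequence converging to the homology of $\Sk(W;L)\otimes_R\Bbbk$. Its column $E^2_{0,*}$ is the skein lasagna module of $(W,L)$ over $\Bbbk$, formed with unframed surfaces.
\end{enumerate}
\end{thm}

\begin{proof}
Smooth families of diffeomorphisms act on the right module of skeins, which gives (1).

Embeddings of balls in $D^4$ can be deformed to similarities, and the surface follows by isotopy extension. So the presheaf attached to $(D^4,L)$ is represented by $L$, and the colimit is $Z(L)$. For a disjoint union, the category of skeins is a product, and the tensor product preserves colimits in each variable. This gives (2).

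Filter the colimit by the skeleta of the quasi-category $\mathcal{C}(W;L)$. This filtration is exhaustive and bounded below, so its spectral sequence converges. Its column $E^2_{0,*}$ is the colimit, over the homotopy category, of the functor which sends a skein to $\bigotimes_iH_*(\CK(L_i)\otimes_R\Bbbk)$. By Theorem \ref{thm:main}, this is the span of the skeins labeled by homology classes, modulo multilinearity, isotopy and the evaluation of lasagna diagrams in balls. That is the definition of the skein lasagna module \cite{MWW,RenWillis}.
\end{proof}

\begin{rmk}
In \cite{MWW}, links and surfaces are framed, and gradings are shifted according to the framing. The operad of framed diagrams maps to $\LL$. So $Z$ is also an algebra over it, and Theorem \ref{thm:skein} holds for framed skeins with the same proof.
\end{rmk}

\appendix
\section*{Appendix}

We show here that surfaces which are not tame can be avoided in families of any dimension. The argument is Tougeron's criterion for infinite codimension \cite{Tougeron}.

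\begin{lemma}\label{lem:tame}
In the spaces of surfaces with admissible grids used above, the inclusion of the tame surfaces is an equivalence.
\end{lemma}

\begin{proof}
Let $\mathcal{O}$ be the ring of germs in two variables, with maximal ideal $\mathfrak{m}$. For a germ $(x,t)$, let $I$ be the product of the three ideals in the definition of tameness. Let $\Sigma_r$ be the set of $r$-jets such that $\dim\mathcal{O}/(I+\mathfrak{m}^r)\geq r$. It is algebraic and does not depend on the coordinates. By Nakayama's lemma, a germ is tame if and only if its $r$-jet avoids $\Sigma_r$ for some $r$, and $\Sigma_{r+1}$ lies in the preimage of $\Sigma_r$.

Every $r$-jet has a tame representative. Indeed, start with polynomials $(x,t)$ of degree at most $r$, and add $v_1^{r+1}+v_2^{r+1}$ to $t$. The partial derivatives of $t$ then have coprime leading forms, so $t$ has finitely many complex critical points. Next, add to $x$ a generic multiple of the $(r+1)$-th power of a generic linear form. Then $x$ does not vanish identically on any complex branch of $t=0$ at the origin. Neither does $J$, for otherwise $x$ would be constant on that branch. By the Nullstellensatz, the three ideals have finite codimension.

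The codimension of $\Sigma_r$ is nondecreasing in $r$. If it were bounded, some irreducible component of some $\Sigma_r$ would have its whole preimage in $\Sigma_{r'}$ for every $r'\geq r$. This contradicts the previous paragraph. So the codimension tends to infinity.

Consider now a family over a manifold $V$ which is tame near a closed subset. Choose $r$ such that $\Sigma_r$ has codimension greater than $\dim V+2$. By Thom's transversality theorem, an arbitrarily small perturbation of $(x,t)$ makes the fiberwise jets avoid $\Sigma_r$ away from this subset and outside the balls. It changes nothing on the subset or inside the balls, where the family is already tame. Small perturbations preserve embeddings and admissibility. So the family is concordant, relative to the subset, to a tame one. This is the criterion of \cite[Section 2.4]{MW} for a weak equivalence.
\end{proof}

\end{document}
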